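\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
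\DeclareMathOperator{\Spec}{Spec}

\title{Non-vanishing of cycle integrals along every closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Traces of cycle integrals are Fourier coefficients of forms of half-integral weight, but a trace does not see an individual closed geodesic. We prove that along every closed geodesic on the modular surface, all but boundedly many Hecke eigenforms of each weight have a non-zero cycle integral, unless a symmetry makes all of them vanish. Consequently, for every ring class character of a real quadratic field, the central Rankin--Selberg $L$-values are non-zero with boundedly many exceptions in each weight, apart from the zeros forced by root numbers. The proof expresses the density of the exceptions as an Iwasawa rank at two different primes and compares the denominators.
\end{abstract}

\maketitle

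% -----------------------------------------------------------

\section{Introduction}\label{s1}

Cycle integrals are the real quadratic counterpart of CM values. Let $d>0$ be a non-square discriminant, and let $\cQ_d$ be the set of primitive integral forms $Q=[a,b,c]=aX^2+bXY+cY^2$ of discriminant $d$. An invertible matrix $g$ acts on forms by $Q|g:=(\det g)^{-1}Q\circ g$. We put $\Gamma:=\SL_2(\Z)$ and
\[
	U_Q:=\begin{bmatrix}-b&-2c\\2a&b\end{bmatrix},\qquad \gamma_Q:=\frac{t+uU_Q}{2}\in\Gamma,
\]
where $(t,u)$ is the least positive solution of $t^2-du^2=4$. Then $U_Q^2=d$ and $U_{Q|g}=g^{-1}U_Qg$. The axis of $\gamma_Q$ in the upper half plane $\mathfrak{H}$ projects to an oriented closed geodesic on $\Gamma\backslash\mathfrak{H}$, and every primitive closed geodesic arises in this way.

Duke--Imamo\={g}lu--T\'{o}th \cite{DIT} summed the cycle integrals of Niebur--Poincar\'{e} series over the classes of discriminant $d$, with a genus character as weight, and found the Fourier coefficients of Poincar\'{e} series of weight $1/2$. From their identity, Matsusaka \cite{M} obtained a modular generating function for the traces of each polyharmonic weak Maass form of weight $0$. For the function in Kronecker's limit formula he evaluated the twisted traces in terms of $L$-values at $s=1$. In this Eisenstein case, Hecke's classical formula also handles class characters that are not genus characters, and the resulting values $L(1,\chi)$ never vanish.\\

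We study the corresponding question for cusp forms, where the $L$-values lie at the center of the critical strip. Let $\cB_k$ be the basis of normalized Hecke eigenforms of the space $S_{2k}$ of cusp forms of weight $2k$ on $\Gamma$, so that $\#\cB_k=k/6+O(1)$. The cycle integral of $f\in S_{2k}$ is
\[
	C_Q(f):=\int_{z_0}^{\gamma_Qz_0}f(z)Q(z,1)^{k-1}dz .
\]
It depends only on the class of $Q$, and $C_{-Q}(f)=(-1)^kC_Q(f)$. Hence it vanishes identically if $k$ is odd and $Q$ is reciprocal, that is, $\Gamma$-equivalent to $-Q$. Our first theorem says that there are very few other zeros.

\begin{thm}\label{Main1}
For every $Q\in\cQ_d$ there is a constant $B_Q$ such that
\[
	\#\{f\in\cB_k\ |\ C_Q(f)=0\}\leq B_Q
\]
for all even $k$, and also for all odd $k$ if $Q$ is not reciprocal.
\end{thm}

We deduce this from a result on weighted traces. Put $\iota:=\mathrm{diag}(-1,1)$, so that $[a,b,c]|\iota=[-a,b,-c]$. For a function $\nu:\cQ_d/\Gamma\to\C$ we write
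\[
	C_\nu(f):=\sum_{Q\in\cQ_d/\Gamma}\nu(Q)C_Q(f).
\]

\begin{thm}\label{Main2}
Let $\varepsilon,\eta\in\{\pm1\}$, and let $\nu\neq0$ satisfy $\nu(-Q)=\varepsilon\nu(Q)$ and $\nu(Q|\iota)=\eta\nu(Q)$. Then $\#\{f\in\cB_k\ |\ C_\nu(f)=0\}$ is bounded as $k$ runs over the positive integers with $(-1)^k=\varepsilon$.
\end{thm}

The set $\cQ_d/\Gamma$ is a narrow ring class group of $F:=\Q(\sqrt d)$. Let $J$ be the class of the negative of the principal form. For a character $\chi$ of this group, let $L(s,f\times\chi)$ be the $L$-function of $f$ over $F$ twisted by $\chi$. It has degree $4$ over $\Q$ and center $s=k$. If $\chi^2=1$ and $\chi(J)=(-1)^{k+1}$, it is a product of two $L$-functions with root number $-1$, and its central value is zero.

\begin{cor}\label{MainCor1}
Let $\chi$ be any character of $\cQ_d/\Gamma$. There is a constant $B_\chi$ such that
\[
	\#\{f\in\cB_k\ |\ L(k,f\times\chi)=0\}\leq B_\chi
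\]
for all $k$, except when $\chi^2=1$ and $\chi(J)=(-1)^{k+1}$. In particular, if $F'$ is a totally real ring class field of $F$, then $L(k,f/F')\neq0$ for all but boundedly many $f\in\cB_k$ for each even $k$.
\end{cor}

For example, $\Q(\sqrt{401})$ has narrow class number $5$. Its non-trivial class characters belong to dihedral Maass forms of eigenvalue $1/4$, and for them the corollary applies in every weight. A second consequence concerns the hyperbolic Poincar\'{e} series $f_{k,Q}(z):=\sum_{Q'\sim Q}Q'(z,1)^{-k}$.

\begin{cor}\label{MainCor2}
For $k\geq 2$ as in Theorem $\ref{Main1}$, the Hecke translates of the single form $f_{k,Q}$ span a subspace of $S_{2k}$ of codimension at most $B_Q$.
\end{cor}

\begin{rmk*}
Our proof gives no effective value for the constants, and it does not decide whether exceptions occur in infinitely many weights. It uses level one in an essential way.
\end{rmk*}

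For a genus character, $C_\chi(f)$ is essentially a product of two Fourier coefficients of a form of weight $k+1/2$, by Kohnen \cite{Kohnen}, and the problem concerns quadratic twists of $L(k,f)$. For $L(k,f)$ itself, mollification gives a positive proportion of non-zero values; see Iwaniec--Sarnak \cite{IS} and Balkanova--Frolenkov \cite{BF}. The recent preprints \cite{Pre1,Pre2} go much further for $L(k,f)$ and its quadratic twists, and \cite{Pre2} bounds the number of exceptions by means of modular forms modulo $2$. We claim no priority for genus characters. Individual geodesics and characters of higher order are not visible in these Fourier coefficients, and for them we do not know an earlier result giving density one. Rankin--Selberg convolutions with a fixed holomorphic form have been treated by mollification over short intervals of weights by Wang--Wang \cite{WW}. In the opposite aspect, Constantinescu--Nordentoft \cite{CN} fixed the form and proved non-vanishing along almost all closed geodesics.\\

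We sketch the proof. Together with $C_\nu$ we consider its twist $C^{(q)}$ by the genus character of an auxiliary prime $q\equiv5\pmod 8$. For a prime $p$ inert in $F$, we show that the equation $C_\nu(f)C^{(q)}(f)=0$ cuts out a Zariski closed subset of the spectrum of a $p$-adic Hecke algebra, up to boundedly many $f$ in each weight. The density $\delta$ of its solutions is then a normalized Iwasawa rank, which lies in $\frac{12}{p^2-1}\Z$. At $p=q$, twisting improves this to $\frac{24}{q^2-1}\Z$. Since $\delta$ does not depend on $p$, a suitable choice of $p$ forces $\delta\in\{0,1\}$. A computation with Poincar\'{e} series excludes $\delta=1$.

The main external inputs are Pa\v{s}k\={u}nas' theory of Banach representations \cite{Pa} and Fu's bound for multiplicities in Iwasawa modules \cite{Fu}. The use of completed homology to count forms goes back to Calegari--Emerton \cite{CE} and Marshall \cite{Mar}. Our splitting of the torus invariants into two lines was suggested by the local sign decomposition of Burungale--Kobayashi--Nakamura--Ota \cite{BKNO}, although we use no Galois cohomology.\\

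Section \ref{s2} contains the computation with Poincar\'{e} series. Section \ref{s3} collects the local representation theory, and Section \ref{s4} applies it to modular symbols. Theorem \ref{Main2} is proved in Section \ref{s5}, and the remaining statements in Section \ref{s6}.

% -----------------------------------------------------------

\section{The hyperbolic Poincar\'{e} series}\label{s2}

Until the end of Section \ref{s5} we fix $d,\nu,\varepsilon,\eta$ as in Theorem \ref{Main2}, and a prime $q$ with
\[
	q\equiv5\pmod 8,\qquad \Bigl(\frac dq\Bigr)=-1.
\]
Such primes exist, because the only real quadratic subfield of $\Q(e^{2\pi i/8})$ is $\Q(\sqrt2)$, in which all primes $\equiv 5\pmod 8$ are inert. In this section $k\geq2$ always satisfies $(-1)^k=\varepsilon$.

Let $\Mat_N$ be the set of integral $2\times2$ matrices of determinant $N$. We normalize the slash operator $f|g$ of weight $2k$ so that scalars act trivially, and put $T_nf:=\sum_{M\in\Mat_n/\Gamma}f|M^{-1}$. Then
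\begin{align}\label{hecke}
	T_mT_n=\sum_{e|(m,n)}e\,T_{mn/e^2}.
\end{align}
If a form has rank one modulo $q$, we let $\chi_q$ of this form be the Legendre symbol of any of its values prime to $q$. Every $Q\in\cQ_d$ is anisotropic modulo $q$, so $\chi_q(Q\circ M)$ is defined whenever $q\,\|\det M$. For $q\,\|\,N$ we set
\begin{align}\label{twist}
	C^{(N)}(f):=\sum_{Q\in\cQ_d/\Gamma}\nu(Q)\int_{z_0}^{\gamma_Qz_0}\sum_{M\in\Mat_N/\Gamma}\chi_q(Q\circ M)\,(f|M^{-1})(z)\,Q(z,1)^{k-1}dz.
\end{align}
The differential form under the integral is $\gamma_Q$-invariant. Factoring $M$ shows that $C^{(qn)}(f)=C^{(q)}(T_nf)$ for $q\nmid n$. We aim at the following statement.

\begin{prp}\label{unbounded}
The number of $f\in\cB_k$ with $C_\nu(f)C^{(q)}(f)\neq0$ is an unbounded function of $k$.
\end{prp}

% -----------------------------------------------------------

\subsection{Analytic aspect}

Consider the cusp form
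\[
	F_k(z):=\sum_{Q\in\cQ_d}\overline{\nu(Q)}\,Q(z,1)^{-k}\in S_{2k}.
\]
The Petersson product $\langle f,f_{k,Q}\rangle$ equals $C_Q(f)$ times a non-zero constant depending only on $k$ and $d$ (see \cite{Katok,Kohnen}). If $\lambda_f(n)$ denotes the eigenvalue of $T_n$, it follows that
\begin{align}\label{spectral}
	C^{(q)}(T_mT_nF_k)=\text{const}\cdot\sum_{f\in\cB_k}\lambda_f(m)\lambda_f(n)\frac{\overline{C_\nu(f)}\,C^{(q)}(f)}{\langle f,f\rangle}.
\end{align}

By a \emph{triple of degree $N$} we mean $(Q_1,Q_2,M)\in\cQ_d\times\cQ_d\times\Mat_N$, identified with $(Q_1|\gamma_1,Q_2|\gamma_2,\gamma_2^{-1}M\gamma_1)$ for $\gamma_1,\gamma_2\in\Gamma$. Write $U_i:=U_{Q_i}$. Since $U_i\equiv d\pmod2$, the matrices
\[
	M_\pm:=\frac{U_2M\pm MU_1}{2}
\]
are integral. They satisfy $M_\pm U_1=\pm U_2M_\pm$ and $M_++M_-=U_2M$. For the integers $A:=-\det M_+$ and $B:=-\det M_-$, a direct calculation gives
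\[
	A+B=dN,\qquad \beta:=\frac{\tr(U_1M^{-1}U_2M)}{2d}=\frac{A-B}{dN}.
\]
This decomposition is familiar from the work of Gross--Zagier \cite{GZ}. We call the triple \emph{crossing} if $|\beta|<1$, that is, if $A,B>0$.

\begin{lmm}\label{asymp}
Let $q\,\|\,N$. As $k\to\infty$, we have $-\sqrt{dk}\,C^{(N)}(F_k)=\Phi_N(k)+o(1)$, where
\[
	\Phi_N(k):=\sum\overline{\nu(Q_1)}\nu(Q_2)\chi_q(Q_2\circ M)\,\kappa(\theta)e^{-ik\theta},\qquad \kappa(\theta):=\Bigl(\frac{2\pi}{ie^{-i\theta}\sin\theta}\Bigr)^{1/2}.
\]
The sum runs over the finitely many crossing triples of degree $N$, and $\theta$ is an angle attached to the triple with $\cos\theta=\beta$. In particular $e^{i\theta}\in\Q(\sqrt{-AB})$. Replacing $Q_1$ by $-Q_1$ exchanges $A$ and $B$ and leaves the summand unchanged.
\end{lmm}

\begin{proof}
We have $Q_1|M^{-1}\neq\pm Q_2$, since $Q_2\circ M\not\equiv0\pmod q$. So these two forms have no common root, and unfolding (\ref{twist}) gives
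\[
	C^{(N)}(F_k)=\sum\overline{\nu(Q_1)}\nu(Q_2)\chi_q(Q_2\circ M)\int\frac{Q_2(z,1)^{k-1}}{(Q_1|M^{-1})(z,1)^{k}}\,dz.
\]
Here the sum is over all triples of degree $N$, and the integral is over the whole axis of $\gamma_{Q_2}$. By an element of $\SL_2(\mathbb{R})$ we move $Q_2$ to $-\sqrt d\,[0,1,0]$. Then $Q_1|M^{-1}$ becomes $-\sqrt d\,[\alpha,\beta,\alpha']$ with $\beta^2-4\alpha\alpha'=1$ and $\alpha\alpha'\neq0$, and the integral becomes
\[
	-\frac1{\sqrt d}\int_0^\infty\bigl(\beta+i(\alpha y-\alpha'/y)\bigr)^{-k}\frac{dy}{y}.
\]
If $|\beta|>1$, then $|\beta|\geq1+1/dN$. The sum of the integrals converges absolutely for $k=2$, so these terms together are exponentially small in $k$.

If $|\beta|<1$, the axes of the two forms intersect. The axes of all the forms $Q_1|M^{-1}$ are locally finite in $\mathfrak H$, so this happens for finitely many triples. For them the last integral, without the factor $-1/\sqrt d$, is
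\[
	\int_{-\infty}^\infty(\cos\theta+i\sin\theta\cosh t)^{-k}dt=k^{-1/2}\bigl(\kappa(\theta)e^{-ik\theta}+o(1)\bigr)
\]
by Laplace's method, where $\cos\theta=\beta$ and $\sin\theta$ has the sign of $\alpha$. Finally, replacing $Q_1$ by $-Q_1$ adds $\pi$ to $\theta$ and multiplies the summand by $\varepsilon(-1)^k=1$.
\end{proof}

% -----------------------------------------------------------

\subsection{Algebraic aspect}

We now produce terms of $\Phi_N$ that cannot cancel.

\begin{lmm}\label{sign}
Suppose that $q\,\|\,N$ and that $\ell:=dN-1$ is prime. For the triples of degree $N$ with $A=1$, we have $\overline{\nu(Q_1)}\nu(Q_2)=\eta|\nu(Q_2)|^2$, and $\chi_q(Q_2\circ M)$ does not depend on the triple.
\end{lmm}

\begin{proof}
Here $\det M_+=-1$ and $Q_1=Q_2|M_+$, which proves the first claim. Put $U:=U_2$, $R:=M_-M_+^{-1}$ and $Z:=MM_+^{-1}$. These integral matrices satisfy
\[
	U^2=d,\qquad R^2=-\ell,\qquad UR=-RU,\qquad UZ=1+R,
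\]
and $\chi_q(Q_2\circ M)=\chi_q(Q_2\circ Z)$.

The lattice $M_2(\Z)$ is unimodular for the bilinear form attached to $\det$. The Gram determinant of $\mathfrak o:=\Z[(d+U)/2]$ has absolute value $d$. The projection of $\mathfrak oZ$ to the orthogonal complement of $\mathfrak o$ is $\mathfrak oU^{-1}R$, whose Gram determinant has absolute value $d(\ell/d)^2$. Hence $\mathfrak o+\mathfrak oZ$ has index $\ell$ in $M_2(\Z)$.

Let $U',R',Z',Q_2'$ belong to a second triple. By the Skolem--Noether theorem there is $g\in\GL_2(\Q)$ with $(U',R',Z')=g^{-1}(U,R,Z)g$, and we take $g$ integral and primitive. Then $\mathfrak o+\mathfrak oZ\subset gM_2(\Z)g^{-1}$. Thus $g$ normalizes $M_2(\Z_r)$ for every prime $r\neq\ell$, and $\det g=\pm\ell^j$. This is a non-zero square modulo $q$, because $\ell\equiv-1\pmod q$ and $q\equiv1\pmod4$. The second claim now follows from $Q_2'\circ Z'=(\det g)^{-1}Q_2\circ Zg$.
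\end{proof}

\begin{lmm}\label{exist}
Let $m\geq1$ be prime to $q$. There are arbitrarily large $N$ such that $m|N$, $q\,\|\,N$, the number $dN-1$ is prime, and some triple of degree $N$ has $A=1$ and $\nu(Q_2)\neq0$.
\end{lmm}

\begin{proof}
Choose $Q=[a,b,c]$ with $\nu(Q)\neq0$ and $(a,mq)=1$, and put $U:=U_Q$. For $Z=[\begin{smallmatrix}-y&-z\\x&y\end{smallmatrix}]$ we have $UZ+ZU=2(by-cx-az)$. Suppose that $Z$ is integral and
\begin{align}\label{linear}
	by-cx-az=1.
\end{align}
Put $N:=-\det Z=y^2-xz$. Then $R:=UZ-1$ lies in the lattice $\mathfrak L$ of integral matrices anticommuting with $U$, and $\det R=dN-1$. If $N>0$, the triple $(Q|\iota,Q,Z\iota)$ has degree $N$ and $M_+=\iota$, so that $A=1$.

Since $Q$ is primitive and $(a,mq)=1$, equation (\ref{linear}) has a solution $Z_0$ with $y\equiv0\pmod{mq^2}$, $x\equiv0\pmod m$ and $x\equiv q\pmod{q^2}$. For it $m|N$ and $q\,\|\,N$. Let $R_0:=UZ_0-1$. Every $R\in R_0+dmq^2\mathfrak L$ comes from a solution $Z\equiv Z_0\pmod{mq^2}$ of (\ref{linear}).

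The lattice $\mathfrak L$ is the orthogonal complement of the primitive sublattice $\Z[(d+U)/2]$ of $M_2(\Z)$. So $\det$ restricts on $\mathfrak L$ to a binary form of discriminant $d$. This form is primitive, since $\det R_0$ is prime to $dmq$. A primitive indefinite form of non-square discriminant represents infinitely many positive primes on each residue class of the variables where its values are prime to the modulus, because each narrow ray class of $F$ contains infinitely many primes of degree one. Hence $\det R$ takes arbitrarily large prime values on $R_0+dmq^2\mathfrak L$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{unbounded}$]
We construct increasing sequences $(m_i)$, $(n_j)$ of integers prime to $q$ such that, for every $s$, the exponential sum
\[
	\Delta_s(k):=\det\Bigl(\sum_{e|(m_i,n_j)}e\,\Phi_{qm_in_j/e^2}(k)\Bigr)_{1\leq i,j\leq s}
\]
is not identically zero on our parity class of $k$. We start from $\Delta_0=1$. Take any $m_s$ prime to $q$ and larger than its predecessors. Then take $N=qm_sn_s$ from Lemma \ref{exist} with $n_s$ larger than its predecessors.

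Put $\ell:=dN-1$, and let $E$ be the field generated by $\sqrt{-1}$ and the square roots of the primes less than $\ell$. A crossing triple of degree at most $N$ has $e^{i\theta}\in E$, unless its degree is $N$ and $\{A,B\}=\{1,\ell\}$. By Lemmas \ref{asymp}, \ref{sign} and \ref{exist}, the latter triples contribute to $\Phi_N(k)$ a sum
\[
	a_+u^k+a_-u^{-k},\qquad u:=\frac{1-\ell+2\sqrt{-\ell}}{1+\ell},\qquad (a_+,a_-)\neq(0,0).
\]
The function $\Phi_N$ occurs only in the entry $(s,s)$. Hence $\Delta_s(k)-(a_+u^k+a_-u^{-k})\Delta_{s-1}(k)$ is a combination of functions $v^k$ with $v\in E^\times$, and so is $\Delta_{s-1}(k)$. The cosets $E^\times$, $uE^\times$, $u^{-1}E^\times$ are distinct, since $\sqrt{-\ell}\notin E$. On a parity class, the functions $v^k$ with $v$ distinct up to sign are linearly independent. Therefore $\Delta_s\neq0$.

All frequencies of $\Delta_s$ have absolute value $1$, so $\Delta_s(k)$ does not tend to $0$. By (\ref{hecke}) and Lemma \ref{asymp}, the matrix $(C^{(q)}(T_{m_i}T_{n_j}F_k))_{i,j\leq s}$ is invertible for infinitely many $k$. For these $k$ the sum (\ref{spectral}) has at least $s$ non-zero terms.
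\end{proof}

% -----------------------------------------------------------

\section{Representations of $\PGL_2(\Q_p)$}\label{s3}

Let $p\geq5$ be a prime with $(\frac dp)=-1$; the case $p=q$ is allowed. We fix an isomorphism $\C\cong\overline{\Q}_p$, and a sufficiently large finite extension $L/\Q_p$ with ring of integers $\cO$ and uniformizer $\varpi$. Put $G:=\PGL_2(\Q_p)$ and $K:=\PGL_2(\Z_p)$. Let $K_n$ be the principal congruence subgroup of level $p^n$, and let $I$ be the pro-$p$ Iwahori subgroup. The group $I$ is torsion-free and $[K:I]=p^2-1$. We write $V_k$ for the space of homogeneous polynomials of degree $2k-2$ in $X,Y$, with $P|g:=(\det g)^{1-k}P\circ g$ and $gP:=P|g^{-1}$.

% -----------------------------------------------------------

\subsection{Iwasawa ranks}

The rings $\cO[[I]]$ and $\cO[[K_1]]$ are Noetherian domains. The ring $\cO[[K]]$ is prime, since $K$ has no non-trivial finite normal subgroup. These facts are proved modulo $\varpi$ in \cite{AB}, and they lift to $\cO$. For a finitely generated $\cO[[K]]$-module $\mathcal Y$ we define
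\begin{align}\label{rank}
	\rk\mathcal Y:=\frac{\mathrm{rank}_{\cO[[I]]}\mathcal Y}{p^2-1}=\frac{\mathrm{rank}_{\cO[[K_1]]}\mathcal Y}{[K:K_1]}.
\end{align}

\begin{lmm}\label{mult}
For fixed $\mathcal Y$ and a fixed finite-dimensional representation $\sigma$ of $K/K_1$ over $L$,
\[
	\dim_L(\mathcal Y\otimes\sigma\otimes V_k)_K=(2k-1)\dim\sigma\cdot\rk\mathcal Y+O(1).
\]
\end{lmm}

\begin{proof}
The group $K_1$ is isomorphic to the first congruence subgroup of $\SL_2(\Z_p)$. If $\rk\mathcal Y=0$, then $\dim(\mathcal Y\otimes V_k)_{K_1}$ is bounded by Fu \cite[Theorem 1.4, $r=1$]{Fu}, and the lemma follows.

In general, let $\mathcal D$ be the localization of $\cO[[K]]$ at the non-zero elements of $\cO[[K_1]]$. It is prime and finite-dimensional over a skew field, hence simple Artinian. So $\mathcal D\otimes\mathcal Y^a\cong\mathcal D^b$ for some integers with $b/a=\rk\mathcal Y$. Clearing denominators gives maps $\mathcal Y^a\to\cO[[K]]^b$ and $\cO[[K]]^b\to\mathcal Y^a$ whose cokernels have rank $0$. The lemma is clear for free modules, and taking coinvariants is right exact. This gives both inequalities.
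\end{proof}

% -----------------------------------------------------------

\subsection{Banach representations, Pa\v{s}k\={u}nas}

Let $\Pi$ be an admissible unitary $L$-Banach representation of $G$ with unit ball $\Pi^0$. Its dual $\cM:=\Hom_\cO(\Pi^0,\cO)$ is a finitely generated $\cO[[K]]$-module, and $\Pi$ is the space of continuous $\cO$-linear maps $\cM\to L$ (see \cite{ST}). The smooth representation $\Pi/\Pi^0$ is locally of finite length \cite[Theorem 2.3.8]{Em}. Its socle has finite length, so it lies in finitely many blocks. Let $\cZ$ be the product of the centers of these blocks. It acts functorially on the objects of the blocks, and in particular it maps to the center of $\End_G(\cM)$.

\begin{thm}[Pa\v{s}k\={u}nas]\label{Pas}
After a finite extension of $L$, the following hold.
\begin{enumerate}
	\item The ring $\cZ$ is a finite product of complete local Noetherian rings, and $\End_G(\cM)$ is finite over $\cZ$. If $\mathfrak r$ is the Jacobson radical of $\cZ$, then $\cM/\mathfrak r\cM$ is dual to a smooth representation of finite length.
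	\item Suppose that $\cZ$ acts on $\Pi$ by scalars. Then $\Pi$ has finite length. Either all its irreducible subquotients are subquotients of continuous principal series, or it is a direct sum of copies of one absolutely irreducible representation.
	\item If $\Pi$ is absolutely irreducible, then either $\Pi^0/\varpi$ is irreducible supersingular, or its semisimplification is contained in that of a sum of two principal series.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal P$ be the sum of the projective envelopes of the duals of the irreducible objects in these blocks. The description of $\cZ$ is \cite[Theorem 1.5]{Pa}, and $\End(\mathcal P)$ is finite over $\cZ$ by \cite{Pa}; see also \cite[Theorem 1.1]{PT}. Hence $\mathcal P/\mathfrak r\mathcal P$ has finite length. Since $\cM$ is a quotient of some $\mathcal P^n$, we obtain (1) and the finiteness of the length in (2). The alternative in (2) follows from \cite[Theorems 1.10 and 1.11]{Pa}, and (3) is \cite[Theorem 1.1]{Pa}.
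\end{proof}

% -----------------------------------------------------------

\subsection{Invariants of the non-split torus}

Fix $Q_0\in\cQ_d$, and let $H$ be its stabilizer in $G$. This is an unramified non-split torus contained in $K$, and it acts simply transitively on $\mathbb P^1(\Q_p)$. Put $H_n:=H\cap K_n\cong\Z_p$ for $n\geq1$. Then $H=\mu\times H_1$ with $\mu$ cyclic of order $p+1$. For a smooth representation $\pi$ in characteristic $p$, let $h^i(\pi)$ be the dimension of the $i$-th cohomology group of $H$ with values in $\pi$. It vanishes for $i\geq2$. Restriction to $H$ has been studied by Morra \cite{Mo} and Chen--Wang \cite{CW}. We give a short proof of the part that we need.

\begin{lmm}\label{modp}
A principal series has $h^0=1$ and $h^1=0$. Each of its irreducible constituents has $h^1\leq h^0\leq1$. An irreducible supersingular representation has $h^0\leq2$.
\end{lmm}

\begin{proof}
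A principal series restricts to the space of locally constant functions on $H$, which gives the first claim. If it is reducible, its constituents are a character, for which $h^0=h^1\leq1$, and a twist of the Steinberg representation, for which the long exact sequence gives $h^0=1$ and $h^1=0$.

By \cite{BL,Br}, a supersingular representation $\pi$ is the cokernel of the Hecke operator $\cT$ on $\text{c-Ind}_K^G\sigma=\bigoplus_v\sigma_v$. Here $v$ runs over the vertices of the tree, and $\sigma_v$ is a twist of $\mathrm{Sym}^r$ with $r\leq p-1$. For adjacent $v,v'$, the component $\sigma_v\to\sigma_{v'}$ of $\cT$ evaluates a polynomial at the point of $\mathbb P^1(\mathbb F_p)$ given by the edge. Its image is spanned by the $r$-th power of the linear form given by the opposite edge.

Let $\mathcal C_n$ be the sum of the $\sigma_v$ over the vertices at distance $n$ from the vertex fixed by $K$. Write $\cT=\cT^++\cT^-$, where $\cT^\pm$ maps $\mathcal C_n$ to $\mathcal C_{n\pm1}$. Each vertex has at least $p>r$ outward edges. Hence $\cT^+$ is injective and $\cT^-$ is surjective, by Vandermonde's determinant. In particular $\cT$ is injective.

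For $n\geq1$ the group $H$ is transitive on the vertices at distance $n$, with stabilizer $H_n$. This stabilizer permutes the $p$ outward edges transitively, so a generator acts on $\sigma_v$ by a single Jordan block. Shapiro's lemma gives $h^0(\mathcal C_n)=h^1(\mathcal C_n)=1$ for $n\geq1$. Moreover $h^0(\mathcal C_0)=h^1(\mathcal C_0)=\dim\sigma^\mu$.

On invariants $\cT^+$ is injective, hence bijective from level $n\geq1$ to level $n+1$. So the cokernel of $\cT$ on invariants is a quotient of $(\mathcal C_0^H\oplus\mathcal C_1^H)/\cT\mathcal C_0^H$, which has dimension $1$. On first cohomology $\cT^-$ is surjective, hence bijective from level $n+1$ to level $n\geq1$. So an element $(y_n)$ of the kernel of $\cT$ is determined by $(y_0,y_1)$, subject to $\cT^-y_1=0$. This kernel has dimension at most $1$. The long exact sequence now gives $h^0(\pi)\leq2$.
\end{proof}

\begin{prp}\label{two}
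Let $\Pi$ be an absolutely irreducible admissible unitary Banach representation of $G$ with no non-zero $H$-invariant continuous linear form. Then $\dim\Pi^H\leq2$.
\end{prp}

\begin{proof}
Put $\pi:=\Pi^0/\varpi$. By Theorem \ref{Pas} (3) and Lemma \ref{modp}, $h^0(\pi)$ is finite and $h^0(\pi)-h^1(\pi)\leq2$. In particular $\cM_H$ is a finitely generated $\cO$-module. For a generator $\gamma$ of $H_1$, the hypothesis says that
\[
	0\longrightarrow\cM^\mu\xrightarrow{\ \gamma-1\ }\cM^\mu\longrightarrow\cM_H\longrightarrow0
\]
is exact. Reducing modulo $\varpi$, we find that $\cM_H/\varpi$ and $\cM_H[\varpi]$ have dimensions $h^0(\pi)$ and $h^1(\pi)$. Therefore $\dim\Pi^H=\mathrm{rank}_\cO\cM_H=h^0(\pi)-h^1(\pi)$.
\end{proof}

% -----------------------------------------------------------

\section{Completed modular symbols}\label{s4}

We keep the notation of Section \ref{s3}. Let $\mathrm{Div}^0$ be the group of divisors of degree $0$ on $\mathbb P^1(\Q)$, and write $\{r,s\}:=(s)-(r)$. For a rational matrix $\gamma$, let $\eta(\gamma)$ be $1$ if $\det\gamma>0$ and $\eta$ otherwise. If $\PGL_2(\Z)$ acts on a set from the right, a \emph{symbol of sign $\eta$} on this set is an additive map $\phi$ from $\mathrm{Div}^0$ to functions on the set such that
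\begin{align}\label{symb}
	\phi(\gamma D)(x)=\eta(\gamma)\phi(D)(x\gamma)\qquad\text{for all }\gamma\in\PGL_2(\Z).
\end{align}

% -----------------------------------------------------------

\subsection{The Hecke algebra}

From now on, $\Pi$ is the space of symbols of sign $\eta$ on $K$ with values in continuous functions $K\to L$. We have $G=K\cdot\PGL_2(\Z[1/p])$, and the two factors intersect in $\PGL_2(\Z)$. So the functions $\phi(D)$ extend uniquely to $G$ in such a way that (\ref{symb}) holds for all $\gamma\in\PGL_2(\Z[1/p])$. The group $G$ then acts by $(g\phi)(D)(x):=\phi(D)(g^{-1}x)$. The translates of $\{0,\infty\}$ under $\Gamma$ generate $\mathrm{Div}^0$, so $\phi\mapsto\phi(\{0,\infty\})$ embeds $\Pi$ as a closed subspace of $C(K,L)$. Thus $\Pi$ is admissible and unitary. Let $\cM$ be its dual.

For $p\nmid n$, the operators
\[
	(T_n\phi)(D)(x):=\sum_{M\in\Mat_n/\Gamma}\phi(M^{-1}D)(xM)
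\]
commute with each other and with $G$. Let $\TT$ be the algebra generated by them and by the center of $\End_G(\cM)$. It is commutative, and it is Noetherian by Theorem \ref{Pas} (1). Its formation commutes with finite extensions of $L$. We always allow eigenvectors to be defined over such an extension $L'$. For a character $x:\TT\to L'$ we write $\Pi_x\subset\Pi\otimes L'$ for the eigenspace, and we regard $x$ as the point $\ker x$ of $\Spec\TT$.

The space $\Hom_K(V_k,\Pi)$ consists of the symbols $\psi$ of sign $\eta$ on $V_k$ whose values are linear forms. The homomorphism belonging to $\psi$ sends $P$ to the symbol
\begin{align}\label{matcoef}
	\psi_P(D)(g):=\psi(D)(P|g),\qquad g\in K.
\end{align}
A cusp form $f$ defines $\phi_f(\{r,s\})(P):=\int_r^sf(z)P(z,1)dz$. Put
\[
	\phi_f^\pm(D)(P):=\tfrac12\bigl(\phi_f(D)(P)\pm\phi_f(\iota D)(P|\iota)\bigr).
\]
If $f$ and $P$ have real coefficients, the substitution $z\mapsto-\bar z$ gives
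\begin{align}\label{conj}
	\phi_f(\iota D)(P|\iota)=(-1)^k\,\overline{\phi_f(D)(P)}.
\end{align}
By the Eichler--Shimura isomorphism, the symbols $\phi_f^\eta$ with $f\in\cB_k$, together with at most one Eisenstein symbol, form a basis of $\Hom_K(V_k,\Pi)\otimes\overline{\Q}_p$. They are eigenvectors of the $T_n$ with distinct systems of eigenvalues. Hence $\phi_f^\eta$ is an eigenvector of all of $\TT$, and we call its character $x_f$.

For a closed set $Y=V(\mathfrak a)\subset\Spec\TT$ we put $\rho(Y):=\rk(\cM/\mathfrak a\cM)$. The space $\Hom_K(V_k,\Pi[\mathfrak a])$ is dual to $(\cM/\mathfrak a\cM\otimes V_k)_K$. So Lemma \ref{mult} and (\ref{rank}) give
\begin{align}\label{count}
	\#\{f\in\cB_k\ |\ x_f\in Y\}=(2k-1)\rho(Y)+O(1),\qquad\rho(Y)\in\frac1{p^2-1}\Z.
\end{align}
This holds for $k$ of both parities. It shows that $\rho(Y)$ depends only on $Y$, and that $\rho$ is subadditive.

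% -----------------------------------------------------------

\subsection{Generic multiplicity one}

Let $\cX$ be the set of forms of discriminant $d$ over $\Z_p$. The map $g\mapsto Q_0|g$ identifies $H\backslash K$ with $\cX$. Hence $\Pi^H$ is the space of symbols of sign $\eta$ on $\cX$ with values in continuous functions. The involution $Q\mapsto-Q$ of $\cX$ is induced by an element of $K$ normalizing $H$. It gives $\TT$-stable decompositions
\[
	\Pi^H=\Pi^{H,+}\oplus\Pi^{H,-},\qquad \cM_H=\cN^+\oplus\cN^-.
\]
Each $f\in\cB_k$ gives a non-zero vector $v_f\in\Pi_{x_f}^{H,(-1)^{k-1}}$, namely
\[
	v_f(D)(Q):=\phi_f^\eta(D)(Q^{k-1}).
\]

By Theorem \ref{Pas} (1) and Lemma \ref{modp}, the module $\cM_H/\mathfrak r\cM_H$ is finite. By the topological Nakayama lemma, $\cN^\pm$ is finitely generated over $\cZ$, hence over $\TT$. For an eigencharacter $x$, the space $\Pi_x^{H,\pm}$ is dual to the fiber $\cN^\pm\otimes_{\TT,x}L'$. Let $W\subset\Spec\TT$ be the closed set on which the fiber of $\cN^+$ or the fiber of $\cN^-$ has dimension at least $2$.

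\begin{thm}\label{multone}
We have $\rho(W)=0$.
\end{thm}

\begin{proof}
Suppose not, and let $Y\subset W$ be a minimal closed set with $\rho(Y)>0$. By subadditivity it is irreducible, say $Y=V(\mathfrak p)$ with $\mathfrak p$ prime. Put $\mathcal R:=\TT/\mathfrak p$.

Let $\cM'$ be the quotient of $\cM/\mathfrak p\cM$ by its $\cO[[I]]$-torsion submodule. Being torsion is unchanged when $I$ is replaced by a commensurable torsion-free compact open subgroup, so this submodule is stable under $G$ as well as $\TT$. Thus $\cM'$ is dual to a closed subrepresentation $\Pi'\subset\Pi$, and $\rk\cM'=\rho(Y)$. Choose $0\neq b\in\mathcal R$ such that the finitely generated $\mathcal R$-modules $\cN^\pm/\mathfrak p\cN^\pm$ and $\cM'_H$ become free after inverting $b$. Let $r_\pm$ be the ranks of the first two. By minimality, $\rho(Y\cap V(b))=0$.

By (\ref{count}), the set $Y\setminus V(b)$ contains points $x_f$ with $k$ of either parity. The vectors $v_f$ show that $r_+\geq1$ and $r_-\geq1$. One of them is at least $2$, because $Y\subset W$. Hence
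\begin{align}\label{three}
	r_++r_-\geq3.
\end{align}

Next we find a point at which the eigenspace is irreducible. Let $\sigma$ be an irreducible cuspidal representation of $K/K_1=\PGL_2(\mathbb F_p)$. The space $\Hom_K(\sigma\otimes V_k,\Pi)$ is the multiplicity space of $\sigma$ in the $\eta$-part of the compactly supported $H^1$ of the modular curve for $\PGL_2$ of level $K_1$, with coefficients in the dual of $V_k$. The Eisenstein part does not contain $\sigma$, and each cuspidal automorphic representation contributes at most one dimension. By strong multiplicity one, $\TT$ acts diagonalizably on this space with one-dimensional eigenspaces.

By Lemma \ref{mult}, the dimension of $\Hom_K(\sigma\otimes V_k,\Pi')$ tends to infinity with $k$, while the kernel of $b$ on it has bounded dimension. So for large $k$ there is $x\in Y\setminus V(b)$ with
\[
	\dim\Hom_K(\sigma\otimes V_k,\Pi'_x)=\dim\Hom_K(\sigma\otimes V_k,\Pi_x)=1.
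\]

No irreducible subquotient of a continuous principal series contains the irreducible $K$-module $\sigma\otimes V_k$. Indeed, such a subquotient is a character, a principal series, or the quotient of a principal series by a character. Finite-dimensional continuous representations of $K$ are semisimple, so $\sigma\otimes V_k$ would embed in the principal series itself. Evaluation at $1$ would give a non-zero linear form on $\sigma\otimes V_k$ invariant under the upper unipotent subgroup of $K$. This is impossible, since $\sigma$ is cuspidal.

The center $\cZ$, formed over $L'$, acts on $\Pi_x$ by scalars. By Theorem \ref{Pas} (2), $\Pi_x$ is a sum of copies of an absolutely irreducible representation. There is only one copy, because $\sigma\otimes V_k$ occurs once. It follows that $\Pi_x=\Pi'_x$, so the continuous dual of $\Pi_x$ is $\cM'\otimes_{\mathcal R,x}L'$.

Since $\cM'$ is torsion-free over $\cO[[I]]$, the sequence
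\[
	0\longrightarrow(\cM')^\mu\xrightarrow{\ \gamma-1\ }(\cM')^\mu\longrightarrow\cM'_H\longrightarrow0
\]
is exact for a generator $\gamma$ of $H_1$. It stays exact after tensoring with $L'$ along $x$, because $\cM'_H[1/b]$ is free and $x(b)\neq0$. So $\Pi_x$ has no non-zero $H$-invariant continuous linear form. Proposition \ref{two} gives $r_++r_-=\dim\Pi_x^H\leq2$, which contradicts (\ref{three}).
\end{proof}

\begin{cor}\label{closed}
Let $s\in\{\pm\}$, and let $\lambda$ be a continuous linear form on $\Pi^{H,s}$. There is a closed set $Y_\lambda\subset\Spec\TT$ with the following property. If $x\notin W$ and $0\neq v\in\Pi_x^{H,s}$, then $\lambda(v)=0$ if and only if $x\in Y_\lambda$.
\end{cor}

\begin{proof}
After multiplication by a power of $p$, the form $\lambda$ is given by an element of $\cN^s$. Let $Y_\lambda$ be the support of $\cN^s/\TT\lambda$. The fiber of $\cN^s$ at $x$ is a line whose dual is spanned by $v$. So both conditions say that $\lambda$ maps to zero in this line.
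\end{proof}

% -----------------------------------------------------------

\section{Proof of Theorem \ref{Main2}}\label{s5}

Again let $(-1)^k=\varepsilon$. We shall show that the sets
\[
	\mathcal E_k:=\{f\in\cB_k\ |\ C_\nu(f)C^{(q)}(f)=0\}
\]
have bounded size. Their definition does not involve $p$.

For a symbol $\phi$ of either sign on $\cQ_d$, put
\[
	\lambda_\nu(\phi):=\sum_{Q\in\cQ_d/\Gamma}\nu(Q)\,\phi(\{\infty,\gamma_Q\infty\})(Q).
\]
By (\ref{symb}), the number $\phi(\{r,\gamma_Qr\})(Q)$ depends neither on the cusp $r$ nor on the representative $Q$ of the class. It is multiplied by the sign of $\phi$ when $Q$ is replaced by $Q|\iota$. Hence $\lambda_\nu$ vanishes on symbols of sign $-\eta$, and
\begin{align}\label{per1}
	C_\nu(f)=\lambda_\nu(v_f).
\end{align}
Similarly we define
\begin{align}\label{uf}
	u_f(D)(Q):=\sum_{M\in\Mat_q/\Gamma}\chi_q(Q\circ M)\,\phi_f^\eta(M^{-1}D)\bigl((Q|M)^{k-1}\bigr).
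\end{align}
Conjugating $M$ by $\gamma\in\GL_2(\Z)$ and using $(\frac{-1}q)=1$, we see that $u_f$ is a symbol of sign $\eta$. The same formula with $\phi_f^{-\eta}$ gives a symbol of sign $-\eta$. Therefore (\ref{twist}) becomes
\begin{align}\label{per2}
	C^{(q)}(f)=\lambda_\nu(u_f).
\end{align}

% -----------------------------------------------------------

\subsection{The case: $p\neq q$}

Here $Q|M\in\cX$ for $Q\in\cQ_d$ and $M\in\Mat_q$. By (\ref{uf}) and (\ref{per2}) we have $C^{(q)}(f)=\lambda'(v_f)$, where
\[
	\lambda'(\phi):=\sum_{Q\in\cQ_d/\Gamma}\nu(Q)\sum_{M\in\Mat_q/\Gamma}\chi_q(Q\circ M)\,\phi(M^{-1}\{\infty,\gamma_Q\infty\})(Q|M).
\]
Both $\lambda_\nu$ and $\lambda'$ are continuous linear forms on $\Pi^{H,-\varepsilon}$ that do not depend on $k$. By Theorem \ref{multone} and (\ref{count}), only boundedly many $f\in\cB_k$ have $x_f\in W$. For the other $f$, Corollary \ref{closed} shows that $f\in\mathcal E_k$ if and only if $x_f\in Y_{\lambda_\nu}\cup Y_{\lambda'}$. So (\ref{count}) gives
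\begin{align}\label{atp}
	\#\mathcal E_k=(2k-1)\rho_p+O(1),\qquad\rho_p\in\frac{1}{p^2-1}\Z.
\end{align}

% -----------------------------------------------------------

\subsection{The case: $p=q$}

Extend the Legendre symbol to a character $\omega$ of $\Q_q^\times$ by $\omega(q)=1$. Since $\omega(-1)=1$, the character $\omega\circ\det$ of $G$ is trivial on $\PGL_2(\Z[1/q])$. Thus
\[
	(\tau\phi)(D)(g):=\omega(\det g)\,\phi(D)(g)
\]
defines an involution of $\Pi$. It satisfies $\tau g=\omega(\det g)g\tau$ for $g\in G$, and $\tau T_n=\omega(n)T_n\tau$. Conjugation by $\tau$ therefore preserves $\End_G(\cM)$ and $\TT$. We write $x\mapsto x^\tau$ for the induced involution of $\Spec\TT$. It preserves $\rho$, because $\tau$ commutes with $I$.

\begin{lmm}\label{twisted}
Formula $(\ref{uf})$, for $Q\in\cX$, defines a non-zero vector of $\Pi^{H,-\varepsilon}$ on which $\TT$ acts by $x_f^\tau$.
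\end{lmm}

\begin{proof}
The formula defines a symbol on $\cX$ of parity $(-1)^{k-1}=-\varepsilon$. With the notation (\ref{matcoef}) for $\psi=\phi_f^\eta$, consider
\[
	v:=\sum_{h\in\Mat_q/\Gamma}\chi_q(Q_0\circ h)\,h\,\psi_{(Q_0|h)^{k-1}}.
\]
It lies in the $G$-stable space $\Pi_{x_f}$. Let $g\in\GL_2(\Z_q)$ and $Q=Q_0|g$. The relation $gM\in h\GL_2(\Z_q)$ matches the classes $h$ with the classes $M\in\Mat_q/\Gamma$. Writing $h^{-1}g=(h^{-1}gM)M^{-1}$, we get
\[
	\bigl(h\,\psi_{(Q_0|h)^{k-1}}\bigr)(D)(g)=\psi(M^{-1}D)\bigl((Q|M)^{k-1}\bigr),\qquad\chi_q(Q_0\circ h)=\omega(\det g)\chi_q(Q\circ M).
\]
Hence $u_f=\tau v$, and $\TT$ acts on it by $x_f^\tau$.

Suppose that $u_f=0$. On the open set of $Q\in\cX$ with $Q\equiv Q_0\pmod q$, the signs $\chi_q(Q\circ M)$ are constant. This set is Zariski dense in the quadric $b^2-4ac=d$, so the powers $Q^{k-1}$ of its elements span $V_k$. Consider the cusp form
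\[
	f^*:=\sum_{M\in\Mat_q/\Gamma}\chi_q(Q_0\circ M)f|M^{-1}=s_\infty q^kf(qz)+q^{-k}\sum_{j=0}^{q-1}s_jf\Bigl(\frac{z+j}q\Bigr),\qquad s_j=\pm1,
\]
on $\Gamma(q)$. By (\ref{conj}), its periods against real polynomials are all real or all purely imaginary. So $f^*=0$ by the Eichler--Shimura isomorphism. The coefficient of $e^{2\pi iz/q}$ then gives $\sum_js_je^{2\pi ij/q}=0$, that is, $s_0=\dots=s_{q-1}$. But $Q_0$ modulo $q$ is equivalent to the norm form of $\mathbb F_{q^2}$, so each sign occurs $(q+1)/2$ times among $s_0,\dots,s_{q-1},s_\infty$. This is a contradiction.
\end{proof}

Only boundedly many $f\in\cB_k$ have $x_f\in W\cup W^\tau$. For the other $f$, equations (\ref{per1}) and (\ref{per2}), Lemma \ref{twisted} and Corollary \ref{closed} show that $f\in\mathcal E_k$ if and only if $x_f\in Y_{\lambda_\nu}\cup Y_{\lambda_\nu}^\tau$. This closed set is defined by a $\tau$-stable ideal $\mathfrak b$, so $\tau$ acts on $\cM/\mathfrak b\cM$. Its two eigenspaces are $\cO[[I]]$-modules. For a quadratic non-residue $n$, the element $\mathrm{diag}(n,1)\in K$ normalizes $I$ and exchanges them. Thus they have equal rank, and the $\cO[[I]]$-rank of $\cM/\mathfrak b\cM$ is even. We conclude that
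\begin{align}\label{atq}
	\#\mathcal E_k=(2k-1)\rho_q+O(1),\qquad\rho_q\in\frac{2}{q^2-1}\Z.
\end{align}

% -----------------------------------------------------------

\subsection{Comparison of the two cases}

The integer $(q^2-1)/24$ is odd, because $q\equiv5\pmod8$. We choose a prime $p>q$ with $(\frac dp)=-1$ such that
\[
	p\not\equiv\pm1\pmod9,\qquad p\not\equiv\pm1\pmod r\quad\text{for all primes }r\geq5\text{ dividing }q^2-1.
\]
These conditions are compatible. The displayed ones allow either value of $(\frac pr)$ for each odd prime $r\neq5$, allow $(\frac p5)=-1$, and impose nothing modulo $8$. So we can make $p$ inert if $F$ ramifies at a prime other than $5$, and also if $F=\Q(\sqrt5)$. Dirichlet's theorem provides $p$. With this choice, the integers $(p^2-1)/12$ and $(q^2-1)/24$ are coprime.

Letting $k\to\infty$ in (\ref{atp}) and (\ref{atq}), we find $\rho_p=\rho_q$. The number $\delta:=12\rho_p$ therefore satisfies
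\[
	\delta\in\frac{12}{p^2-1}\Z\ \cap\ \frac{24}{q^2-1}\Z=\Z.
\]
Since $\#\cB_k=(2k-1)/12+O(1)$, we have
\[
	\#\mathcal E_k=\delta\cdot\#\cB_k+O(1),\qquad\delta\in\{0,1\}.
\]
If $\delta=1$, then $\cB_k\setminus\mathcal E_k$ has bounded size, contrary to Proposition \ref{unbounded}. Hence $\delta=0$ and $\#\mathcal E_k$ is bounded. This proves Theorem \ref{Main2}. \qed

% -----------------------------------------------------------

\section{Proof of Theorem \ref{Main1} and the corollaries}\label{s6}

Fix $Q$ and $\varepsilon=(-1)^k$, and let $\mathbf 1_Q$ be the characteristic function of the class of $Q$. Under the hypothesis of Theorem \ref{Main1} we have $\mathbf 1_Q+\varepsilon\mathbf 1_{-Q}\neq0$. So for at least one sign $\eta$ the function
\[
	\nu:=\mathbf 1_Q+\varepsilon\mathbf 1_{-Q}+\eta\bigl(\mathbf 1_{Q|\iota}+\varepsilon\mathbf 1_{-Q|\iota}\bigr)
\]
is non-zero, and it has the symmetries required in Theorem \ref{Main2}. For $f\in\cB_k$, equation (\ref{conj}) gives $C_{Q|\iota}(f)=(-1)^k\overline{C_Q(f)}$. Thus $C_Q(f)=0$ implies $C_\nu(f)=0$, and Theorem \ref{Main1} follows.\\

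The Hecke translates of $f_{k,Q}$ span the same space as the $f\in\cB_k$ with $\langle f,f_{k,Q}\rangle\neq0$, that is, with $C_Q(f)\neq0$. This gives Corollary \ref{MainCor2}.\\

Finally, let $\chi$ be a character of $\cQ_d/\Gamma$. In this group the class of $Q|\iota$ is $JQ$, and that of $-Q$ is $JQ^{-1}$. For $\varepsilon=(-1)^k$ we therefore have
\[
	C_\chi(f)=C_\nu(f),\qquad\nu:=\tfrac12\bigl(\chi+\varepsilon\chi(J)\chi^{-1}\bigr).
\]
The function $\nu$ has the required symmetries with $\eta=\chi(J)$. It is zero only if $\chi^2=1$ and $\chi(J)=-\varepsilon$. Outside this case, Theorem \ref{Main2} shows that $C_\chi(f)\neq0$ for all but boundedly many $f\in\cB_k$.

Up to a non-zero factor, $C_\chi(f)$ is the period over $\mathbb A_\Q^\times F^\times\backslash\mathbb A_F^\times$ of a vector in the automorphic representation generated by $f$, taken against the Hecke character attached to $\chi$. By Waldspurger \cite{W}, a non-zero period of this kind forces $L(k,f\times\chi)\neq0$. (For fundamental $d$ an explicit formula is given by Popa \cite{Po}.) If $F'$ is a totally real ring class field, then $L(s,f/F')$ is a finite product of such $L$-functions, all with $\chi(J)=1$. This proves Corollary \ref{MainCor1}. \qed

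% -----------------------------------------------------------

\end{document}
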